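\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

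\begin{document}

\title[Stable cohomology of strata of $k$-differentials]{Stable cohomology of strata of $k$-differentials via the Hodge bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the low degree rational cohomology of the projectivized strata of $k$-differentials, $k\geq 2$, that have many zeros of order prime to $k$. Each connected component has the cohomology of a polynomial ring on the tautological divisor class, in a range that is linear in the genus and in the number of these zeros. In particular, nine such zeros force the Picard group to have rank one in genus at least $13$. The stability theorems of Chen--Larson and Tosteson require more than $g$ simple zeros, whereas ours requires none. The main step is a vanishing theorem for the homology of spaces of flat cone metrics with prescribed holonomy, which we prove by passing to strata of abelian differentials.
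\end{abstract}

\maketitle

\section{Introduction}

\subsection{Strata of $k$-differentials}

All curves are complex and all moduli spaces are considered as stacks. Cohomology has rational coefficients unless others are indicated. Fix integers $g\geq 2$ and $k\geq 1$. A {\em signature} is a vector $\mu=(m_1,\ldots,m_n)$ of integers $m_i>-k$ with sum $k(2g-2)$. It determines the {\em projectivized stratum}
$$
\cP^k(\mu)=\Big\{(C,x_1,\ldots,x_n)\ :\ \omega_C^{\otimes k}\simeq \mathcal{O}_C\big(\textstyle\sum m_ix_i\big)\Big\}\subset \M_{g,n}.
$$
This is a smooth closed substack (see~\cite{BCGGM}). The inequalities $m_i>-k$ say that the associated flat surfaces have finite area. A stratum carries the following {\em tautological classes}:
\begin{itemize}
\item the first Chern class $\eta$ of the line bundle whose fiber is spanned by a $k$-differential with divisor $\sum m_ix_i$;
\item the restrictions of the classes $\psi_i$ and $\kappa_j$ of $\M_{g,n}$.
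\end{itemize}
By~\cite{Che}, the classes of the second family are multiples of powers of $\eta$.

The connected components of strata are studied in~\cite{CG} and~\cite{AA}. Much less is known about their higher cohomology (see the survey~\cite{CY}). For $k\geq 3$ there is a specific difficulty: a $k$-differential has no horizontal foliation, and the stratum has no action of ${\rm GL}_2^+(\RR)$.

\subsection{Stable cohomology}

By Harer stability and the theorem of Madsen--Weiss, the cohomology of $\M_{g,n}$ is freely generated by the $\kappa$ and $\psi$ classes in low degree. The corresponding statement for a stratum is that its cohomology is $\QQ[\eta]$ in low degree.

Chen and Larson proved this for the signatures $(m_1,\ldots,m_j,1,\ldots,1)$, where $m_1,\ldots,m_j$ are fixed, $g$ tends to infinity, and the simple zeros are unlabeled~\cite{CL}. Tosteson independently proved it for $k=1$, through an $h$-principle that also applies to higher $k$~\cite{Tos}. Both proofs regard the stratum as the complement of a discriminant in a family of linear systems, and both need more than $g$ simple zeros. Tosteson asked whether some form of stability persists outside of his range~\cite[Section~1.3]{Tos}. We show that it does for every $k\geq2$, and that simple zeros are not needed.

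\begin{definition}
For a prime $p$, let $\nu_p(\mu)$ be the number of positive entries of $\mu$ that are not divisible by $p$.
\end{definition}

\begin{theorem}\label{th:main}
Let $k\geq 2$ and $q\geq 0$. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $g\geq 3q+7$, and $\nu_p(\mu)\geq 2q+5$ for every prime $p$ dividing $k$;
\item[(b)] $2g\geq 3q+5$, and $\nu_p(\mu)\geq 2q+5$ for every prime $p$.
\end{enumerate}
Then, for every connected component $\cP$ of $\cP^k(\mu)$, the morphism
$$
\QQ[\eta]\to H^*(\cP,\QQ)
$$
is an isomorphism in degrees at most $q$ and is injective in degree $q+1$.
\end{theorem}

For example, (a) applies to all strata of quadratic differentials with at least $2q+5$ zeros of odd order and $g\geq 3q+7$. For any $k\geq 2$ and any fixed $m>0$ prime to $k$, it applies to $(m,\ldots,m)$ in a range of degrees linear in $g$.

For fixed $k$ and $q$, the theorem covers a proportion of the partitions of $k(2g-2)$ that tends to $1$ with $g$, since almost all partitions have at least $2q+5$ parts equal to $1$. The proportion of partitions with more than $g$ such parts tends to $0$.

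\begin{corollary}\label{cor:main}
Under the assumptions of Theorem~\ref{th:main}, the unprojectivized stratum has no rational cohomology in degrees $1,\ldots,q$. If $q\geq 2$, then $\Pic(\cP)\otimes\QQ$ has dimension one and is spanned by $\eta$. In particular, this is the case if $g\geq 13$ and at least nine zeros have order prime to $k$.
\end{corollary}

\subsection{Flat metrics with prescribed holonomy}

Let $a=(a_1,\ldots,a_n)$ be a vector of real numbers $a_i>-1$ with sum $2g-2$. For a stratum we will take $a_i=m_i/k$. Each point $t$ of the Teichm\"uller space $\cT=\cT_{g,n}$ carries a conformal flat metric with cone angles $2\pi(a_i+1)$, which is unique up to scale~\cite{Tro}. The turning numbers of closed curves for this metric define a map
$$
b:\cT\to V,
$$
where $V$ is a real affine space of dimension $2g$ (see Section~\ref{ssec:turning}). It is a lift of the holonomy map of Veech~\cite{Vee}. The preimage of $\cP^k(\mu)$ in $\cT$ is a union of fibers $\cL_v=b^{-1}(v)$.

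\begin{definition}
Let $\rho(a)$ be the largest number of blocks in a partition of $\{1,\ldots,n\}$ such that $\sum_{i\in I}a_i$ is a non-negative integer for every block $I$.
\end{definition}

\begin{theorem}\label{th:acyclic}
For all $v\in V$ and all $j\leq n-\rho(a)-3$, we have $\widetilde{H}_j(\cL_v,\ZZ)=0$.
\end{theorem}

For $j=-1$ this means that $\cL_v$ is non-empty. The constant $3$ cannot be lowered: the stratum $\cP^2(3,1)$ has $n-\rho(a)=1$ and is empty~\cite{MS}.

To prove Theorem~\ref{th:acyclic} we do not work on $\cL_v$ itself. We pair its equation $b-v$ with the real part of an abelian differential, and obtain a function on the Hodge bundle of $\cT$. This function determines the homology of $\cL_v$, and it is linear in the period coordinates of each stratum of abelian differentials. These differentials do have horizontal foliations. We use them to show that the only contribution comes from differentials whose graph of horizontal saddle connections has at most $\rho(a)$ components, and such differentials form a set of large codimension.

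\subsection{Relation to the conjecture of Chen--Larson}

Chen and Larson conjectured that $\eta^{\lfloor g/3\rfloor+1}=0$ on $\cP^k(\mu)$. In the other direction, for $k\geq 2$ they proved that $\eta^i\neq0$ if $i\leq g/3$ and there are at least $g+i+1$ simple zeros~\cite{CL}. By Theorem~\ref{th:main}(b), we have $\eta^i\neq 0$ as soon as
$$
i\leq (g-1)/3\quad\text{and}\quad \nu_p(\mu)\geq 4i+3\ \text{ for all primes $p$.}
$$
When $3$ does not divide $g$, this reaches the last degree allowed by their conjecture.

Our method relies on cone angles that are not multiples of $2\pi$. It says nothing about strata of holomorphic abelian differentials, for which $\rho(a)=n$. Strata for which $\nu_p(\mu)$ is small for some prime $p$ dividing $k$ are not covered by Theorem~\ref{th:main} either.

\section{Homology of the fibers of the holonomy map}

This section contains the proof of Theorem~\ref{th:acyclic}. Its homology and cohomology groups have integer coefficients unless others are indicated. We write $\rho=\rho(a)$. We may assume that $\rho<n$, so that some $a_i$ is not an integer.

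\subsection{Turning numbers}\label{ssec:turning}

Let $S$ be a closed oriented surface of genus $g$ and let $Z=\{x_1,\ldots,x_n\}\subset S$. Given a flat metric on an open subset of $S$, the {\em turning number} of an immersed closed curve is its total geodesic curvature divided by $2\pi$. Since the metric is flat, this is a real cohomology class on the bundle of tangent directions, evaluated on the lift of the curve.

We let $V$ be the set of real cohomology classes of degree one on the bundle of tangent directions of $S\setminus Z$ that take
\begin{itemize}
\item the value $1$ on the fiber;
\item the value $a_i+1$ on the lift of a small positive loop around $x_i$.
\end{itemize}
It is an affine space over $W=H^1(S,\RR)$. The class $b(t)\in V$ is the turning number of the cone metric attached to $t$. The map $b$ is real analytic~\cite{Vee}.

For a finite set $\Sigma\subset S$, we use the perfect pairing
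$$
H^1(S\setminus\Sigma,\RR)\times H^1(S,\Sigma;\RR)\to\RR,\qquad \langle c,x\rangle=\int_S x\wedge c,
$$
where $x$ is represented by a form that vanishes near $\Sigma$. If $c$ extends to $S$, then $\langle c,x\rangle$ depends only on the image of $x$ in $W$.

\subsection{A function on the Hodge bundle}

Let $Y$ be the complement of the zero section in the Hodge bundle of $\cT$. It is a complex manifold of dimension $4g-3+n$. The map $(t,\omega)\mapsto(t,[\re\omega])$ is a diffeomorphism from $Y$ to $\cT\times(W\setminus\{0\})$. We fix $v\in V$ and set
$$
\Phi(t,\omega)=\langle b(t)-v,[\re\omega]\rangle,\qquad Y^+=\{\Phi>0\}\subset Y.
$$

The {\em special points} of $(t,\omega)$ are the points of $Z$ and the zeros of $\omega$. They form a set $\Sigma$ of cardinality $s$, with $n\leq s\leq 2g-2+n$. A {\em stratum} $\cH$ of $Y$ is a connected component of the locus where $s$ has a given value. It is a locally closed complex submanifold of dimension $2g+s-1$, on which the class $[\omega]\in H^1(S,\Sigma;\CC)$ gives local coordinates.

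Let $\varphi_\omega$ be the turning number of the flat metric $|\omega|$ on $S\setminus\Sigma$. We set
$$
c=\varphi_\omega-v\in H^1(S\setminus\Sigma,\RR).
$$
The class $\varphi_\omega$ is integral, so $c$ is locally constant along a stratum. For $y\in\Sigma$, put $a_y=a_i$ if $y=x_i$, and $a_y=0$ if $y\notin Z$. On a small positive loop $\delta_y$ around $y$ we have
\begin{equation}\label{eq:loop}
c(\delta_y)=\ord_y(\omega)-a_y.
\end{equation}
The next lemma is a version of the reciprocity law behind Abel's theorem.

\begin{lemma}\label{lem:linear}
On each stratum we have $\Phi=\langle c,[\re\omega]\rangle$.
\end{lemma}

\begin{proof}
We have to show that $\langle b(t)-\varphi_\omega,[\re\omega]\rangle=0$. Write the cone metric of $t$ as $e^\sigma|\omega|$. The function $\sigma$ is harmonic on $S\setminus\Sigma$ and has at most logarithmic singularities at $\Sigma$. By the formula for the geodesic curvature under a conformal change, $b(t)-\varphi_\omega$ is represented by a constant multiple of $*d\sigma$.

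Choose a smooth function $h$ on $S$ that vanishes on $\Sigma$ and satisfies $dh=\re\omega$ near $\Sigma$. As $*\re\omega=\im\omega$, we have
$$
(\re\omega-dh)\wedge *d\sigma=d\big(\sigma\,\im\omega-h\,{*d\sigma}\big).
$$
The integral of $\sigma\,\im\omega-h\,{*d\sigma}$ over a circle of radius $\varepsilon$ around a special point is $O(\varepsilon|\log\varepsilon|)$. The lemma follows from Stokes' formula.
\end{proof}

The following statement is a real analogue of the dimensional reduction isomorphism of Donaldson--Thomas theory (see the appendix of~\cite{Dav}).

\begin{lemma}\label{lem:reduction}
The map $b$ is a submersion, and $\widetilde{H}_j(\cL_v)\simeq H_{j+2g}(Y,Y^+)$ for all $j$.
\end{lemma}

\begin{proof}
Suppose that $db$ is not surjective at $t$. Then its image is annihilated by $[\re\omega]$ for some $\omega\neq0$. The function $\Phi$ associated with $v=b(t)$ therefore has a critical point at $(t,\omega)$. We restrict it to the stratum of this point, and Lemma~\ref{lem:linear} gives $c=0$. By~\eqref{eq:loop}, all the $a_i$ are then integers, contrary to our assumption.

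Thus $u=b-v:\cT\to W$ is a submersion between contractible manifolds. The Thom isomorphism gives
$$
\widetilde{H}_{i}(\cT\setminus\cL_v)\simeq H_{i+1-2g}(\cL_v),\qquad \widetilde{H}_{i}(W\setminus\{0\})\simeq H_{i+1-2g}({\rm point}),
$$
compatibly with $u$. Hence the relative homology of the map $u:\cT\setminus\cL_v\to W\setminus\{0\}$ in degree $j+2g$ is $\widetilde H_j(\cL_v)$.

Choose a linear automorphism $\iota$ of $W$ such that $\langle w,\iota w\rangle>0$ for all $w\neq 0$. The projection $Y^+\to\cT\setminus\cL_v$ is a bundle of open half-spaces, so its section $t\mapsto(t,\iota u(t))$ is a homotopy equivalence. The projection $Y\to W\setminus\{0\}$ is also a homotopy equivalence. These two equivalences identify the inclusion $Y^+\subset Y$ with $\iota\circ u$.
\end{proof}

\subsection{Upward curves}

An immersed closed curve $\gamma$ in $S\setminus\Sigma$ is {\em upward} for $\omega$ if $\im\omega(\gamma')>0$ everywhere. An upward curve remains upward after a small deformation of $\omega$ in its stratum. Given a stratum $\cH$, we put $\cH^+=\cH\cap Y^+$ and consider the closed subset
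$$
\cZ=\{\omega\in\cH\setminus\cH^+\ :\ c(\gamma)\leq0\text{ for every upward curve }\gamma\}.
$$
The deformation in the next proof is classical in the theory of measured foliations (compare~\cite{MinWei}).

\begin{lemma}\label{lem:push}
The inclusion $\cH^+\subset\cH\setminus\cZ$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Let $\gamma$ be an upward curve. Translating $\gamma$ horizontally by a small amount $x$ sweeps out an immersed annulus. Let $\beta_\gamma$ be the push-forward of $\theta(x)\,dx$, where $\theta\geq0$ is a bump function of integral $1$. This is a closed real form that vanishes near $\Sigma$, and it satisfies
$$
\beta_\gamma\wedge\im\omega\geq0,\qquad\langle c,[\beta_\gamma]\rangle=c(\gamma).
$$
If $\beta$ is a non-negative combination of such forms, then $(\re\omega+\beta)\wedge\im\omega>0$ outside of $\Sigma$. So $\omega+\beta$ defines a translation structure with the same singularities and the same upward curves as $\omega$.

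Let $z\mapsto\omega_z$ be a map from a compact polyhedron $K$ to $\cH\setminus\cZ$. We cover $K$ by the open set $O_0=\{z:\Phi(\omega_z)>0\}$ and by finitely many open sets $O_j$, $j\geq 1$, over each of which there is a curve $\gamma_j$ that is upward and satisfies $c(\gamma_j)>0$. Let $(\lambda_j)$ be a partition of unity subordinate to this cover. For $\tau\geq0$ we set
$$
\omega_{z,\tau}=\omega_z+\tau\sum_{j\geq1}\lambda_j(z)\beta_{\gamma_j}\in\cH.
$$
For fixed $z$, this path is a straight line in period coordinates, and its origin and velocity depend continuously on $z$. Hence $\omega_{z,\tau}$ is continuous in $(z,\tau)$. By Lemma~\ref{lem:linear},
$$
\Phi(\omega_{z,\tau})=\Phi(\omega_z)+\tau\sum_{j\geq1}\lambda_j(z)c(\gamma_j).
$$
If $z\in O_0$, then the path stays in $\cH^+$. If $z\notin O_0$, then the coefficient of $\tau$ is positive, and the path avoids $\cZ$ because some $\gamma_j$ remains upward. By compactness, all the $\omega_{z,\tau}$ lie in $\cH^+$ for large $\tau$. Taking $K$ to be a ball whose boundary is mapped to $\cH^+$ proves the lemma.
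\end{proof}

Let $\Gamma\subset S$ be the graph whose vertices are the special points and whose edges are the horizontal saddle connections between them.

\begin{lemma}\label{lem:graph}
If $\omega\in\cZ$, then $\Gamma$ has at most $\rho$ connected components.
\end{lemma}

\begin{proof}
Each component $D$ of $S\setminus\Gamma$ is either a horizontal cylinder or a minimal component, in which every infinite horizontal half-leaf is dense (see~\cite{MT}). We first show that $c(\delta)=0$ for every simple closed curve $\delta$ that surrounds an end of $D$.\smallskip

\noindent\textit{Cylinders.} Almost every vertical trajectory is recurrent, and closing one up gives an upward curve $\gamma$ that meets $D$. Inside $D$ we may let $\gamma$ wind around the cylinder any number of times, in either direction, while keeping it upward. Thus $c(\gamma)+j\,c(\delta)\leq0$ for all $j\in\ZZ$, and so $c(\delta)=0$.\smallskip

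\noindent\textit{Minimal components.} Choose a vertical segment $I\subset D$ and an infinite horizontal half-leaf in $D$. The half-leaf meets $I$ in a dense sequence of distinct points $p_0,p_1,\ldots$. For $i\leq j$, let $\gamma_{ij}$ be the loop that follows the leaf from $p_i$ to $p_j$ and returns to $p_i$ along $I$. If we put $w(p_j)=c(\gamma_{0j})$, then $c(\gamma_{ij})=w(p_j)-w(p_i)$.

If $p_j$ is below $p_i$, then tilting the horizontal part of $\gamma_{ij}$ slightly and rounding the corners gives an upward curve. If $p_j$ is above $p_i$, the same holds for the reverse of $\gamma_{ij}$. It follows that $w$ is a non-decreasing function of the height on a dense subset of $I$. Given $\varepsilon>0$, we can therefore find a subsegment $I'\subset I$ on which $w$ varies by less than $\varepsilon$.

A {\em return loop} is a loop that follows a horizontal leaf from $I'$ to its first return to $I'$ and then closes up along $I'$. Its homology class is constant on each interval of continuity of the first return map, and each of these intervals contains some $p_i$. Hence $|c|<\varepsilon$ on all return loops.

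Now consider the infinite horizontal separatrices at the end of $D$ surrounded by $\delta$. Let $N$ be their number. It is positive, as $D$ contains no closed leaf. Follow each separatrix until it first meets $I'$. For any two consecutive separatrices, a nearby horizontal leaf runs along one of them, then along $\Gamma$, then along the other. So $\delta$ is homologous in $D$ to a signed sum of $N$ return loops, and $|c(\delta)|<N\varepsilon$. Since $N$ does not depend on $\varepsilon$, we get $c(\delta)=0$.\smallskip

Let $G$ be a component of $\Gamma$. The boundary of a regular neighborhood of $G$ consists of curves $\delta$ as above, and it is homologous in $S\setminus\Sigma$ to $\sum_{y\in G\cap\Sigma}\delta_y$. By~\eqref{eq:loop},
$$
\sum_{x_i\in G}a_i=\sum_{y\in G\cap\Sigma}\ord_y(\omega).
$$
If $G$ contained no point of $Z$, the left-hand side would be zero and the right-hand side positive. So the components of $\Gamma$ define a partition of $Z$ into non-empty blocks whose weights are non-negative integers. There are at most $\rho$ of them.
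\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:acyclic}]
We use the duality $H_i(M,M\setminus A)\simeq H_c^{\dim M-i}(A)$ for a closed subset $A$ of an oriented manifold $M$, where $H_c^*$ is sheaf cohomology with compact supports.

Let $\cH$ be a stratum with $s$ special points and let $\omega\in\cZ$. By Lemma~\ref{lem:graph}, the graph $\Gamma$ contains a forest with $s-\rho$ edges. These edges are independent in $H_1(S,\Sigma;\ZZ)$, and $\im\omega$ vanishes on them. So, in period coordinates, $\cZ$ is contained in a countable union of real linear subspaces of codimension $s-\rho$. The countable sum theorem of dimension theory gives
$$
\dim\cZ\leq 2(2g+s-1)-(s-\rho)\leq 6g-4+n+\rho.
$$
By Lemma~\ref{lem:push} and duality, $H_c^i(\cH\setminus\cH^+)\simeq H_c^i(\cZ)$, and this group vanishes for $i>6g-4+n+\rho$.

The conditions $|\Sigma|\leq s$ define a finite filtration of $Y\setminus Y^+$ by closed subsets. The successive differences are disjoint unions of spaces $\cH\setminus\cH^+$. Hence $H^i_c(Y\setminus Y^+)$ vanishes in the same degrees. Since $Y$ has real dimension $8g-6+2n$, we obtain
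$$
H_i(Y,Y^+)=0\quad\text{for } i\leq 2g-3+n-\rho.
$$
We conclude with Lemma~\ref{lem:reduction}.
\end{proof}

\section{Computation of the stable cohomology}

We return to a signature $\mu$ with $k\geq2$, and to rational coefficients. Theorem~\ref{th:acyclic} allows us to replace the stratum by an infinite covering of $\M_{g,n}$. We compute the cohomology of this covering by letting zeros collide, as Chen and Larson do for the stratum itself~\cite{CL}.

\subsection{The Abel--Jacobi covering}

We identify the Jacobian $J(C)$ with $H^1(C,\RR)/H^1(C,\ZZ)$ through the holonomy of flat unitary connections. For a pointed curve we write $N_\mu=\omega_C^{\otimes k}(-\sum m_ix_i)\in J(C)$. Given a positive integer $r$ prime to $k$, we consider the coverings
$$
\hM(\mu)\to\M_r(\mu)\to\M_{g,n}
$$
defined as follows:
\begin{itemize}
\item a point of $\M_r(\mu)$ is a pointed curve with an $r$-th root of $N_\mu$ in $J(C)$;
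\item a point of $\hM(\mu)$ is a pointed curve with a lift $\alpha\in H^1(C,\RR)$ of $N_\mu$. Its image in $\M_r(\mu)$ is given by $\alpha/r$.
\end{itemize}
The stratum $\cP^k(\mu)$ is the locus $\{\alpha=0\}$ in $\hM(\mu)$.

Over $\hM(\mu)$, the section $N_\mu$ of the universal Jacobian is homotopic to the zero section through the multiples of $\alpha$. So the line bundle $N_\mu$ on the universal curve is topologically a pull-back from the base. In other words, if $D_i$ is the $i$-th section, then $k\,c_1(\omega)-\sum m_i[D_i]$ is the pull-back of a class $\eta\in H^2(\hM(\mu))$, which extends the class $\eta$ of the stratum. We restrict this identity to $D_i$, and use that $c_1(\omega(\sum_j D_j))\cdot[D_i]=0$. This shows that the relations of~\cite{Che} hold on $\hM(\mu)$:
\begin{equation}\label{eq:taut}
\psi_i=\frac{\eta}{m_i+k},\qquad\kappa_j=(2g-2+n)\Big(\frac{\eta}{k}\Big)^j.
\end{equation}

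For the purpose of the induction, we choose a set of markings with positive orders and call them {\em free}. The other markings are {\em fixed}. We put
$$
\nu=\min_{\ell\nmid r}\ \#\{i\text{ free}\ :\ \ell\nmid m_i\},
$$
where $\ell$ runs over the positive integers that do not divide $r$. An integer $Q\geq0$ is {\em stable} if $3Q\leq g-4$, or if $r=1$ and $3Q\leq 2g-2$.

\begin{proposition}\label{pr:cover}
If $Q$ is stable and $\nu\geq2Q+1$, then
$$
H^0(\M_r(\mu))\otimes\QQ[\eta]\to H^*(\hM(\mu))
$$
is an isomorphism in degrees less than $Q$ and is injective in degree $Q$.
\end{proposition}

Let us first explain how this proposition implies the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let all zeros be free, and let $Q=q+1$. In case (b) we take $r=1$. In case (a) we take for $r$ the largest divisor of $\prod_{m_i>0}m_i$ that is prime to $k$. An integer $\ell$ that does not divide this $r$ either has a prime factor in common with $k$, or divides none of the positive $m_i$. In both cases $Q$ is stable and $\nu\geq2q+5$, so Proposition~\ref{pr:cover} applies.

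Put $a_i=m_i/k$. At least $2q+5$ of the $a_i$ are not integers. A block of integral weight cannot contain exactly one of them, and a block that contains $j\geq 2$ of them contributes at least $j-1\geq j/2$ to $n-\rho(a)$. Hence $n-\rho(a)\geq q+3$.

The cone metric of $t\in\cT$ induces a flat Hermitian metric on $\omega_C^{\otimes k}$ away from the markings, which extends to a flat metric on $N_\mu$. Its holonomy is $k\,b(t)$ modulo $\ZZ$, up to a sign fixed by conventions. Therefore the continuous lifts $\cT\to H^1(S,\RR)$ of $N_\mu$ are, up to this sign, the maps $k(b-v)$ with $v\in V$ and $kv$ integral. So the pull-back of the pair $(\hM(\mu),\cP^k(\mu))$ to $\cT$ is a disjoint union of pairs $(\cT,\cL_v)$.

By Theorem~\ref{th:acyclic}, these pairs have no homology in degrees at most $q+1$. The spectral sequence for the action of the mapping class group then shows that $H^i(\hM(\mu),\cP^k(\mu))=0$ for $i\leq q+1$. Thus the restriction from $\hM(\mu)$ to $\cP^k(\mu)$ is an isomorphism in degrees at most $q$, and is injective in degree $q+1$. Together with Proposition~\ref{pr:cover}, this gives the theorem on each connected component.
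\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The unprojectivized stratum is a $\CC^*$-bundle with Euler class $\eta$, so the first statement follows from the Gysin sequence.

For the second one, write $\cP$ as the quotient of a smooth variety by a finite group $G$, and choose an equivariant smooth projective compactification $\overline{P}$ of this variety. The space $H^1(\overline P)^G$ injects into $H^1(\cP)=0$. Hence $(\Pic(\overline P)\otimes\QQ)^G$ injects into $H^2(\overline P)^G$. The kernel of $H^2(\overline P)^G\to H^2(\cP)$ is spanned by divisors supported on the boundary. It follows that $\Pic(\cP)\otimes\QQ$ injects into $H^2(\cP)=\QQ\eta$.
\end{proof}

\subsection{Cohomology of the finite coverings}

We use the following two results.
\begin{itemize}
\item In degrees $i$ with $3i\leq 2g-2$, the cohomology of $\M_{g,n}$ is the polynomial ring on $\kappa_1,\kappa_2,\ldots$ and $\psi_1,\ldots,\psi_n$ (see~\cite{MW},~\cite{Loo}, and~\cite{Wah} for the range).
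\item Consider an $r$-spin structure on a compact connected surface of genus $g$ with non-empty boundary, with any boundary condition. In degrees $i$ with $6i\leq2g-8$, its stabilizer has the same rational cohomology as the whole mapping class group~\cite{RW}.
\end{itemize}

\begin{lemma}\label{lem:spin}
If $Q$ is stable, then $H^*(\M_r(\mu))$ agrees with
$$
H^0(\M_r(\mu))\otimes\QQ[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_n]
$$
in degrees at most $Q$.
\end{lemma}

\begin{proof}
For $r=1$ this is the first result. In general, write $kk'=1+rj$. The map $L\mapsto L^{\otimes k'}\otimes\omega_C^{\otimes -j}$ is a bijection from the $r$-th roots of $N_\mu$ to the $r$-th roots of $\omega_C(-\sum k'm_ix_i)$. Thus a component of $\M_r(\mu)$ corresponds to the stabilizer $G'$ of an $r$-spin structure on the punctured surface, inside the pure mapping class group $G$. We write $\QQ[G/G']=\QQ\oplus E$, and we have to show that $H^i(G,E)=0$ for $i\leq Q$.

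Let $\widetilde G$ be the mapping class group of the surface with $n$ boundary circles. It is a central extension of $G$ by $\ZZ^n$. The preimage of $G'$ in $\widetilde G$ contains, with finite index, the stabilizer of an $r$-spin structure relative to the boundary. The second result and the transfer give $H^i(\widetilde G,E)=0$ for $i\leq Q$. By the Hochschild--Serre spectral sequence, the first non-zero group $H^i(G,E)$ injects into $H^i(\widetilde G,E)$. The lemma follows.
\end{proof}

\subsection{Collisions of free markings}

From now on we assume that $Q$ is stable and that $\nu\geq 2Q+1$. Let $n'\geq\nu$ be the number of free markings, and let $B=\M_{g,n-n'}$ be the moduli space of curves with the fixed markings. We let $U\to B$ be the $n'$-th fiber power of the universal curve. The definitions of the two coverings extend to $U$, and we obtain
$$
\widehat U\to U_r\to U.
$$
Their fibers over a point of $B$ are written $\widehat X\to X\to C^{n'}$.

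Put $H=H^1(C)\simeq H^1(J(C))$. This space acts on $H^*(X)$ by cup-product, through the map $N_\mu:C^{n'}\to J(C)$. This action defines Koszul differentials
$$
\Sym^pH\otimes H^j(X)\to\Sym^{p-1}H\otimes H^{j+1}(X).
$$

\begin{lemma}\label{lem:fiber}
For all $d\leq Q$, the following sequence is exact:
$$
0\to\Sym^dH\otimes H^0(X)\to\cdots\to H\otimes H^{d-1}(X)\to H^d(X)\to H^d(\widehat X)\to0.
$$
\end{lemma}

\begin{proof}
We may extend scalars to $\CC$. Let $\Lambda=H_1(J(C),\ZZ)$. A character $\chi$ of $\Lambda$ defines a local system on $C^{n'}$, and we have
$$
H^*(C^{n'},\chi)=\bigotimes_{i\text{ free}}H^*(C,\chi^{-m_i}),\qquad H^*(X,\CC)=\bigoplus_{\chi^r=1}H^*(C^{n'},\chi).
$$
A factor with $\chi^{m_i}\neq1$ is concentrated in degree $1$.\smallskip

\noindent\textit{Step 1: the Koszul complex is exact at $\Sym^pH\otimes H^j(X)$ for all $p\geq1$ and $j\leq Q$.} We treat each $\chi$ separately. Let $e_1$ be the number of factors with $\chi^{m_i}\neq1$. The space $H$ acts by zero on these factors. It acts on each of the other factors by $-m_i$ times the cup-product, and we may remove this non-zero constant by rescaling.

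We filter the complex by the number $e_2$ of factors that lie in $H^2(C)$. Let $A$ be the module $\CC\oplus H=H^*(C)/H^2(C)$. The associated graded complex is a sum of copies of the Koszul complexes of the modules $A^{\otimes n''}$, where $n''=n'-e_1-e_2$, shifted by $e_1+2e_2$. So it is enough to prove exactness at
$$
\Sym^pH\otimes(A^{\otimes n''})^{j'},\qquad j'=j-e_1-2e_2.
$$
Note that $n''\geq2j'+1$, because $n'\geq 2Q+1$.

The part of this complex with $p+j'=d'$ is a homogeneous polynomial functor of degree $d'$ in the vector space $H$. By Schur--Weyl duality, its exactness can be checked on the multilinear part for $H=\CC^{d'}$. This multilinear part has a basis indexed by the partial matchings between $\{1,\ldots,d'\}$ and $\{1,\ldots,n''\}$. The degree $j'$ is the size of the matching, and the differential adds one pair. We recognize the augmented cochain complex of the $d'\times n''$ chessboard complex (compare~\cite{RR}). By~\cite{BLVZ}, this simplicial complex is $(m-2)$-connected, where
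$$
m=\min\big(d',\,n'',\,\lfloor(d'+n''+1)/3\rfloor\big).
$$
Since $d'\geq j'+1$ and $n''\geq2j'+1$, we have $m\geq j'+1$. So its reduced cohomology vanishes in degree $j'-1$, as required.\smallskip

\noindent\textit{Step 2: the cokernel is $H^d(\widehat X)$.} The cellular chains of $\widehat X$ form a finite complex of finitely generated free $\CC[\Lambda]$-modules. If $\chi^r\neq1$, then $\chi^{m_i}\neq 1$ for at least $\nu$ free indices, so $H_j(C^{n'},\chi)=0$ for $j\leq Q$. By Nakayama's lemma, the localization of $H_j(\widehat X,\CC)$ at $\chi$ vanishes for these $j$. Thus $H_d(\widehat X,\CC)$ is a module of finite length, and it is the direct sum of its completions at the characters with $\chi^r=1$.

For such a character, we filter the chain complex by the powers of the corresponding maximal ideal. By the Artin--Rees lemma, the resulting spectral sequence converges to the completed homology. Its first page is $\Sym^p(\Lambda\otimes\CC)\otimes H_j(C^{n'},\chi)$, and its first differential is dual to the Koszul differential (compare~\cite{PS}). By Step~1, its second page vanishes for $p\geq1$ and $j\leq Q$. Summing over $\chi$, we find that $H_d(\widehat X)$ maps isomorphically onto the kernel of $H_d(X)\to\Lambda\otimes H_{d-1}(X)$. This is the dual of the remaining assertion.
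\end{proof}

Let $\Pi$ be the set of partitions of $\{1,\ldots,n\}$ in which no block contains two fixed markings. For $\pi\in\Pi$ we use the following notation:
\begin{itemize}
\item $|\pi|$ is the number of blocks, and $e(\pi)=n-|\pi|$;
\item $\mu_\pi$ is the vector of the sums of the $m_i$ over the blocks. It is again a signature, since the free orders are positive;
\item $c_\pi$ is the number of connected components of $\M_r(\mu_\pi)$.
\end{itemize}
The space $U$ is stratified according to which markings coincide. The stratum indexed by $\pi$ has complex codimension $e(\pi)$. Its preimages in $U_r$ and $\widehat U$ are $\M_r(\mu_\pi)$ and $\hM(\mu_\pi)$.

\begin{lemma}\label{lem:betti}
In degrees at most $Q$, the morphism $H^*(U_r)\to H^*(\widehat U)$ is surjective. Moreover
$$
\sum_{i\leq Q}\dim H^i(\widehat U)\,t^i\equiv\frac{1}{1-t^2}\sum_{\pi\in\Pi}c_\pi t^{2e(\pi)}\pmod{t^{Q+1}}.
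$$
\end{lemma}

\begin{proof}
The morphism $U_r\to B$ is smooth and projective. By Deligne's theorems~\cite{Del}, its Leray spectral sequence degenerates and the local systems $\Sym^pH\otimes H^j(X)$ on $B$ are semi-simple. So the sequence of Lemma~\ref{lem:fiber} splits as a sequence of local systems. In particular, the morphism from the second page of the Leray spectral sequence of $U_r$ to that of $\widehat U$ is surjective on the rows of index at most $Q$. Therefore all differentials that leave these rows vanish for $\widehat U$ as well. This gives the first statement.

For a graded local system $E$ on $B$, put $P(E)=\sum_{i,j}\dim H^i(B,E^j)\,t^{i+j}$. For the rest of the proof we compute modulo $t^{Q+1}$. By the previous paragraph, the Poincar\'e series of $\widehat U$ is $F(1)$, where
$$
F(z)=\sum_{p\geq0}(-zt)^pP\big(\Sym^pH\otimes H^*(X)\big)
$$
and $\Sym^pH$ is placed in degree $0$.

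We compute $F$ by adding auxiliary points, following Looijenga~\cite{Loo}. Let $U_{r,N}$ be the $N$-th fiber power of the universal curve over $U_r$. Let $P_N$ be the Poincar\'e series of the part of $H^*(U_{r,N})$ on which the symmetric group $S_N$ acts by the sign. The sum over $N$ of the sign parts of $H^*(C)^{\otimes N}$ is the tensor product of $\Sym^*H$ with the exterior algebra on $H^0(C)\oplus H^2(C)$. The Leray spectral sequence of $U_{r,N}\to B$ thus gives
\begin{equation}\label{eq:first}
\sum_{N\geq0}(-z)^NP_N=(1-z)(1-zt^2)F(z).
\end{equation}

On the other hand, we may stratify $U_{r,N}$ according to which points coincide. Each stratum is a space $\M_r(\mu')$, where $\mu'$ is obtained from some $\mu_\pi$ by adding entries equal to $0$, and it has $c_\pi$ components. By Lemma~\ref{lem:spin}, the strata have no odd cohomology in degrees at most $Q$, so the Gysin sequences break into short exact sequences in this range. Hence, in these degrees, $H^*(U_{r,N})$ is the permutation representation of $S_N$ on the following data:
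\begin{itemize}
\item a stratum and one of its components;
\item a monomial in the $\kappa$ classes;
\item a power of $\psi$ for each block of the partition that defines the stratum.
\end{itemize}
Such a datum is fixed by a transposition if two auxiliary points lie in the same block, or if two auxiliary points form singletons with the same power of $\psi$. Otherwise its stabilizer is trivial. So the multiplicity of the sign representation is the number of free orbits. In a free orbit, each block of $\pi$ receives at most one auxiliary point, which raises the degree by $2$, and the other auxiliary points carry distinct powers of $\psi$. This gives
\begin{equation}\label{eq:second}
\sum_{N\geq0}(-z)^NP_N=\frac{\prod_{j\geq0}(1-zt^{2j})}{\prod_{j\geq1}(1-t^{2j})}\ \sum_{\pi\in\Pi}c_\pi t^{2e(\pi)}\left(\frac{1-zt^2}{1-t^2}\right)^{|\pi|}.
\end{equation}
We compare~\eqref{eq:first} with~\eqref{eq:second}, cancel the factor $(1-z)(1-zt^2)$, and set $z=1$. This yields the stated value of $F(1)$.
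\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{pr:cover}]
We argue by induction on $Q$, for all signatures and all choices of free markings at once. For $Q=0$ the statement holds because $\hM(\mu)\to\M_r(\mu)$ is surjective.

Let $Q\geq1$, and let $\pi\in\Pi$ be such that $e=e(\pi)$ satisfies $2\leq2e\leq Q$. We declare a block of $\pi$ to be free if all its elements are free. Merging two markings lowers $\nu$ by at most $2$. So the invariant $\nu$ of $\mu_\pi$ is at least
$$
2Q+1-2e\geq2(Q-2e+1)+1.
$$
By the induction hypothesis for $Q-2e+1$, in degrees $j\leq Q-2e$ the space $H^j(\hM(\mu_\pi))$ has dimension $c_\pi$ if $j$ is even, and vanishes if $j$ is odd.

Consider the Gysin spectral sequence of the stratification of $\widehat U$. It converges to $H^*(\widehat U)$, and its first page in total degree $i$ is
$$
H^i(\hM(\mu))\ \oplus\bigoplus_{e(\pi)\geq1}H^{i-2e(\pi)}(\hM(\mu_\pi)).
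$$
Its differentials raise $i$ by one and increase $e(\pi)$. The part of $H^i(\hM(\mu))$ that survives is the image $R^i$ of $H^i(\widehat U)$. For $i\leq Q$, Lemma~\ref{lem:betti} shows that $R^i$ lies in the image of $H^i(\M_r(\mu))$. By Lemma~\ref{lem:spin} and~\eqref{eq:taut}, it follows that $R^i=0$ if $i$ is odd, and that
$$
R^i\subset H^0(\M_r(\mu))\cdot\eta^{i/2}
$$
if $i$ is even.

Let $i\leq Q$ be even. Adding up these bounds, we find
$$
\dim H^i(\widehat U)\leq\sum_{2e(\pi)\leq i}c_\pi.
$$
By Lemma~\ref{lem:betti}, this inequality is an equality. Hence multiplication by $\eta^{i/2}$ is an isomorphism from $H^0(\M_r(\mu))$ to $R^i$, and no non-zero differential ends in total degree $i$. No non-zero differential ends in an odd total degree $i\leq Q$ either, since the possible targets vanish. Therefore $H^i(\hM(\mu))=R^i$ for all $i<Q$, which completes the induction.
\end{proof}

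\end{document}
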